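\documentclass[letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\SH}{\mathcal{S}\mathrm{pt}}
\newcommand{\HH}{\mathcal{S}\mathrm{pc}_\bullet}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\wE}{\widetilde{\mathbf{E}}}
\newcommand{\wP}{\widetilde{\mathbf{E}}\mathcal{P}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
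\newcommand{\N}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator*{\colim}{colim}

\title{The motivic tom Dieck splitting theorem\\ for linearly reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the motivic tom Dieck splitting of Gepner and Heller from finite groups of invertible order to all linearly reductive group schemes. These include tori, $\mu_p$ in characteristic $p$, and reductive groups in characteristic zero. The proof rests on a proper base change theorem for good moduli spaces and on an Adams isomorphism twisted by a dualizing spectrum. The latter answers a question of Bachmann for stacks with the resolution property.

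\paragraph{Mathematics Subject Classification 2020.} Primary: 14F42, 55P91. Secondary: 14D23, 14L24, 55P92.
\end{abstract}

\tableofcontents

\section{Introduction}

For a compact Lie group $G$, the fixed points of a suspension spectrum $\Sigma^\infty X$ split as a sum over the conjugacy classes of closed subgroups. The summand of $H$ is obtained by suspending $X^H$ by the adjoint representation of the Weyl group and taking homotopy orbits. This is the theorem of tom Dieck \cite{tD}, in the form given in \cite[Chapter V]{LMS}.

In algebraic geometry the role of compact Lie groups is played by linearly reductive group schemes. Their motivic homotopy theory was constructed by Hoyois \cite{Ho} and extended to stacks by Khan--Ravi \cite{KR}. Gepner--Heller \cite{GH} proved the splitting theorem and the Adams isomorphism for finite constant groups of invertible order. Bachmann \cite{Ba} used their results to describe equivariant motivic spectra by transfers, and asked whether the Adams isomorphism holds for every proper \'etale morphism of stacks. For more general groups there are concentration theorems \cite{KR,Ha} and a Tate construction for $\Gm$ \cite{Ka}, but we know of no splitting theorem.

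We prove the splitting for all linearly reductive groups. The general statement, Theorem~\ref{thm:main}, applies to any linearly reductive gerbe. It thus covers fixed points for a normal subgroup, as well as twisted forms. The basic case reads as follows.

\begin{theorem}[Motivic tom Dieck splitting]\label{thm:intro}
Let $G\subseteq \GL_n$ be a linearly reductive group scheme over a connected noetherian affine scheme $B$. Suppose that every geometric conjugacy class of linearly reductive subgroups has a representative over $B$. For a based motivic $G$-space $X$ there is a natural equivalence
\[
\Theta_X:\bigoplus_{(H)}\bigl(\D_{\W H}\otimes\Sigma^\infty X^H\bigr)_{\hh\W H}\xrightarrow{\ \sim\ }(\Sigma^\infty X)^G,
\]
where $(H)$ runs over these conjugacy classes and $\W H=N_G(H)/H$.
\end{theorem}

The supposition on representatives only serves to simplify the formula, and Theorem~\ref{thm:main} does without it. It holds if $G$ is constant or diagonalizable, or if $B$ is the spectrum of an algebraically closed field.

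Here $(-)_{\hh W}$ denotes motivic homotopy orbits, and $\D_W$ is a dualizing spectrum which becomes invertible on free $W$-schemes. It is trivial if $W$ is finite \'etale, so the theorem of \cite{GH} is recovered over noetherian bases. In general $\D_W$ is not the Thom spectrum of the adjoint representation. If $W$ is split reductive of rank $r$ with $N$ positive roots, its underlying spectrum is $S^{2N+r,N+r}$. For instance, over a perfect field $k$ we obtain
\[
\one^{\Gm}\simeq \one\oplus\bigoplus_{n\ge1}\Gm\wedge\Sigma^\infty\mathbb{P}^\infty_+
\qquad\text{and}\qquad
[\one,\one]^{\Gm}\cong \mathrm{GW}(k)\oplus\bigoplus_{n\geq1}K^{\mathrm{MW}}_1(k).
\]
Linear reductivity cannot be dropped: the formula is false for $\Z/p$ in characteristic $p$ (Remark~\ref{rem:wild}).

For finite groups, the proof depends on the ambidexterity of finite \'etale maps. This is not available here, because $G$ and $G/H$ need be neither proper nor smooth. Three ingredients take its place.

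The first is Theorem~\ref{thm:bc}: pushforward along a good moduli space morphism satisfies base change and the projection formula. For constructible sheaves of $\Q$-vector spaces on complex stacks, base change is due to Kinjo \cite{Ki}, who also argues by induction on stabilizers. Our inductive step uses the contraction principle, as in \cite{Br,Ri}, on the cone of invariants of $V\oplus V^\vee$.

The second is the Adams isomorphism for smooth good morphisms, Theorem~\ref{thm:adams}. We deduce it from base change, which reverses the order of \cite{GH}; in particular their theorem is not used. The dualizing spectrum is modeled on that of Klein \cite{Kl}.

The third is a transfer for the conjugacy class $G/N_G(H)$. When this scheme is smooth we use a trace, in the manner of Becker and Gottlieb. When it is not, we correct the trace by a pair of isogenies of tori. The splitting then follows from a filtration by isotropy as in \cite{GH}, with Bachmann's orbit stack \cite{Ba} extended to linearly reductive subgroups.

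\paragraph{Outline:}
Section~\ref{sec:emht} collects the results we quote. Section~\ref{sec:filt} sets up the isotropy filtration and the stack of subgroups. Section~\ref{sec:fp} treats geometric fixed points and base change. The Adams isomorphism is proved in Section~\ref{sec:adams} and the splitting in Section~\ref{sec:split}.

\paragraph{Notation:}
A group scheme is \emph{linearly reductive} if it is affine, flat and finitely presented, and taking invariants is exact. It is \emph{nice} if it is an extension of a finite \'etale group of invertible order by a group of multiplicative type. A \emph{stack} is an algebraic stack of finite type over a noetherian ring which is quasi-affine over some $\B\GL_n$, and which is defined over $\Q$ or has nice stabilizers. (Non-noetherian bases, which \cite{GH} allow, are not treated.) For a vector bundle $V$ we write $S(V)=V\smallsetminus 0$, and $T^V$ for its Thom spectrum. We write $X(D)$ for the character group of $D$.

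\section{Equivariant motivic homotopy theory}\label{sec:emht}

\subsection{Equivariant geometry}

A finite type morphism $\varphi:\Y\to\M$ is \emph{good} if it is cohomologically affine and $\varphi_*\cO$ is coherent. A \emph{linearly reductive gerbe} is a morphism which is fppf locally $\B G\to S$ with $G$ linearly reductive. Such a gerbe is smooth and good. The main example is $[S/G]\to[S/(G/N)]$, where the normal subgroup $N$ acts trivially on $S$. We use the following facts.

\begin{itemize}
\item[(G1)] A noetherian algebraic stack is quasi-affine over some $\B\GL_n$ if and only if it has affine stabilizers and the resolution property \cite{Gr}. Hence stacks are closed under fiber products and quasi-projective extensions. They are also closed under rigidification along linearly reductive groups, since pushforward along the resulting gerbe is exact and preserves vector bundles.

\item[(G2)] If $\Y\to\X$ is quasi-projective, there is a vector bundle torsor over $\Y$ which is affine over $\X$ and cohomologically affine. This is Jouanolou's device \cite[Proposition 2.20]{Ho}. One also uses that an algebraic stack which is affine over $\B\GL_n$, with linearly reductive stabilizers at closed points, is cohomologically affine \cite{AHR}.

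\item[(G3)] Good morphisms are stable under base change. A cohomologically affine morphism of finite type is a good morphism followed by an affine one. Disjoint closed substacks have disjoint closed images in a good moduli space \cite{Al1,Al2}.

\item[(G4)] A linearly reductive group scheme $H$ has a canonical smooth normal subgroup $H^0_{\mathrm{sm}}$ with connected reductive fibers, and $H/H^0_{\mathrm{sm}}$ is finite locally free \cite[\S9]{AHR}.

\item[(G5)] Let $\Y$ be a stack with affine good moduli space $M$. Every point of $M$ is in the image of a flat finitely presented $M'\to M$ over which $\Y\cong[\spec A/H]$. Here $H$ is linearly reductive over $M'$, and some fiber of $H$ has a fixed point on $\spec A$. Once the residual gerbe has been neutralized, this is the local structure theorem \cite[Theorem 1.1 and \S8]{AHR} combined with Luna's fundamental lemma.
\end{itemize}

Let $\gamma:\cG\to\M$ be a linearly reductive gerbe. A quasi-coherent sheaf $F$ on $\cG$ is canonically the sum of $\gamma^*\gamma_*F$ and a \emph{moving} sheaf, meaning one killed by $\gamma_*$. For $Y$ quasi-affine over $\cG$, the Weil restriction $Y^\gamma\to\M$ is locally the scheme of fixed points. The map $\gamma^*Y^\gamma\to Y$ is a closed immersion. If $Y$ is smooth over $\cG$, then $Y^\gamma$ is smooth over $\M$ and the normal bundle is moving \cite[Proposition A.8.10]{CGP}.

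The next lemma shows in particular that $\B G$ is a stack in our sense for every $G$ in Theorem~\ref{thm:intro}.

\begin{lemma}\label{lem:nice}
Let $G$ be a linearly reductive group over a connected noetherian algebraic stack which is not defined over $\Q$. Then $G$ has a characteristic subgroup $D$ of multiplicative type such that $G/D$ is finite \'etale of invertible order.
\end{lemma}

\begin{proof}
By Nagata's theorem $\T=G^0_{\mathrm{sm}}$ is a torus at a point of positive characteristic, so it is a torus. Near a point of characteristic $\ell\ge0$, the group $G/\T$ is fppf locally $\Delta\rtimes\Gamma$. Here $\Delta$ is a diagonalizable $\ell$-group, trivial if $\ell=0$, and $\Gamma$ is constant of invertible order \cite[\S2]{AOV}.

Fix a non-invertible prime $p$. We look for a normal subgroup $G_p\supseteq\T$ of multiplicative type and of index prime to $p$, with $G_p/\T$ a $p$-group. There is at most one. If $\ell=p$, the preimage of $\Delta$ will do. Indeed, $\Delta$ is connected at the given point, so its action on $X(\T)$ and the commutator map to the \'etale group $\mathrm{Hom}(\Delta,\T)$ are trivial nearby. If $\ell\neq p$, then $G_p$ exists exactly when $\Gamma$ has a normal abelian Sylow $p$-subgroup $P$ which acts trivially on $\Delta$ and $\T$, and whose commutator pairing into $\T[|P|]$ is trivial. This is an open and closed condition. By connectedness $G_p$ exists globally.

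The subgroups $G_p$ commute with each other, because their commutators are pairings between groups of coprime orders. Let $D$ be their product.
\end{proof}

\subsection{Motivic spectra}

Let $\HH(\X)$ be the $\infty$-category of based presheaves on smooth quasi-affine $\X$-stacks which satisfy Nisnevich excision and are invariant under vector bundle torsors. Inverting all Thom spaces gives $\SH(\X)$. Thus $\SH(\B G)$ is the category of motivic $G$-spectra, and pushforward to the base is $(-)^G$. We use the following results of \cite{Ho,KR}; see \cite[\S\S2--3]{Ba} for the comparison of definitions.

\begin{itemize}
\item[(S1)] Every morphism $f$ has a symmetric monoidal pullback $f^*$. The category $\SH(\X)$ is generated by the compact objects $\Sigma^{-V}Y_+$, where $Y_+=p_\#\one$ for $p:Y\to\X$ smooth and affine. In particular $f_*$ preserves colimits.

\item[(S2)] The six operations exist for quasi-projective $p$. We have $p_!\simeq p_*$ if $p$ is projective, and $p_\#\simeq p_!\Sigma^{T_p}$ if $p$ is smooth with tangent bundle $T_p$. The functors $p_\#$ and $p_!$ satisfy the projection formula and commute with arbitrary pullback. Projective pushforward commutes with smooth $\#$-pushforward.

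\item[(S3)] Localization and homotopy purity hold. Pullback to a Nisnevich cover is conservative, and pullback to a vector bundle torsor is fully faithful.
\end{itemize}

Dualizing the cofiber sequence $S(V)_+\to\one\to T^V$ shows that $S(V)_+$ is dualizable, with
\begin{equation}\label{eq:dual}
(S(V)_+)^\vee\simeq \Sigma\,\Sigma^{-V}S(V)_+.
\end{equation}

\section{Filtering by isotropy}\label{sec:filt}

\subsection{The locus of maximal isotropy}

The \emph{size} of a linearly reductive group $H$ is the pair consisting of $\dim H$ and the order of $H/H^0_{\mathrm{sm}}$. Sizes are well ordered lexicographically. They are locally constant in families by (G4), and proper linearly reductive subgroups have smaller size.

The \emph{height} of $\Y\to\M$ is the largest size of a linearly reductive subgroup of a relative stabilizer at a geometric point. It does not change on passing to a vector bundle torsor over $\Y$, because a linearly reductive group acting on an affine space by affine maps has a fixed point. The following lemma is a variant of a construction in \cite{ER}.

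\begin{lemma}\label{lem:max}
Let $\varphi:\Y\to\M$ be good, with $\varphi_*\cO=\cO$ and $\Y\neq\varnothing$. Then $\varphi$ has a height $s$, and there is a closed substack $\cZ\subseteq\Y$ with the following properties.
\begin{enumerate}
\item $\cZ$ is a linearly reductive gerbe of size $s$ over a closed substack of $\M$.
\item $\Y\smallsetminus\cZ$ has height $<s$.
\item The conormal sheaf of $\cZ$ is moving.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\M$ by finitely many charts as in (G5), with $H$ of constant size on each. The largest of these sizes is the height $s$. Let $\cZ$ be the substack of those $T$-points whose relative automorphism group is linearly reductive over $T$ and of size $s$.

In a chart, such an automorphism group is a flat closed subgroup of $H_T$ with the same fibers, so it equals $H_T$. Hence $\cZ$ is empty in the chart if $H$ has size $<s$. Otherwise $\cZ=\B H\times\spec(A/I)$, where $I$ is the ideal generated by the moving part of $A$. All three properties follow.
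\end{proof}

By (G2) and (G3), every nonempty quasi-projective stack over such a $\Y$ also has a height.

\subsection{Universal spectra}

Fix $\Y\to\M$ and a size $s$. Consider the localizing subcategory of $\SH(\Y)$ generated by the objects $p_\#F$, where $p:Y\to\Y$ is smooth and quasi-projective and $Y$ has height $<s$ over $\M$. It is a compactly generated tensor ideal. Its right orthogonal consists of the objects which vanish on all such $Y$, and is also a localizing tensor ideal. The two projections are therefore given by tensoring with the outer terms of a cofiber sequence
\[
\EE_{<s}\to\one\to\wE_{<s}.
\]
We define $\EE_{\le s}$ and $\wE_{\leq s}$ likewise.

\begin{lemma}\label{lem:E}
Suppose that $\Y\to\M$ is cohomologically affine and that $p:\Y'\to\Y$ is quasi-projective. If $\Y'$ has height $<s$, then $p^*\wE_{<s}=0$. In general, $p^*$ carries the sequence above to the corresponding sequence for $\Y'\to\M$.
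\end{lemma}

\begin{proof}
For the first claim we may assume, by (G2), that $\Y'$ is cohomologically affine and affine over $\Y$. Embed it as a closed substack of a vector bundle $Y_0$ over $\Y$. If $Y_0$ has height $\ge s$, remove the substack given by Lemma~\ref{lem:max}, which misses $\Y'$. Then choose a vector bundle torsor $Y_1$ over the complement which is affine over $\Y$. Since $\Y'$ is cohomologically affine, it lifts to a closed substack of $Y_1$.

The height drops at each such step. So $p$ factors through a smooth $Y_n$ of height $<s$, on which $\wE_{<s}$ vanishes. The second claim follows from the first and from base change for $\#$-pushforward.
\end{proof}

Two cases have their own notation. For a good morphism $f$, we write $\EE_f=\EE_{\le(0,1)}$ and call the objects of its ideal \emph{free}. For a linearly reductive gerbe of size $s$, we write $\wP=\wE_{<s}$. In the latter case, having height $<s$ means having no fixed points. (A gerbe of non-constant size is treated one component at a time.)

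\subsection{The stack of subgroups}

Let $f:\X\to\cS$ be a linearly reductive gerbe with relative inertia group $I_f$. Let $\N$ classify points of $\X$ together with a closed linearly reductive subgroup $H$ of $I_f$ at that point. The tautological subgroup $H$ is normal in the inertia of $\N$, and we let $\cW$ be the rigidification. For each connected component $c$ we obtain a commutative square
\[
\begin{array}{ccc}
\N_c&\xrightarrow{\ b_c\ }&\X\\
{\scriptstyle\gamma_c}\big\downarrow\ &&\ \big\downarrow{\scriptstyle f}\\
\cW_c&\xrightarrow{\ g_c\ }&\cS .
\end{array}
\]
We write $|c|$ for the size of $H$, and drop the index $c$ when it is fixed. The argument below in characteristic zero is the usual rigidity argument for reductive subgroups, which goes back to Richardson.

\begin{proposition}\label{prop:sub}
The following hold.
\begin{enumerate}
\item $\N=\coprod_c\N_c$, and each $b_c$ is affine of finite type. Locally on $\cS$, where $\X=\B G$, the stack $\N_c$ is a finite disjoint union of stacks $\B N_G(H)$ with $N_G(H)$ linearly reductive. In particular, $g_c$ is a linearly reductive gerbe followed by a finite \'etale map.

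\item There is a factorization $b_c=rq$, with $r:\X_1\to\X$ smooth and affine, and with $q$ a torsor under a finite group $A$ of multiplicative type. There are tori $\T_1,\T_2$ over $\X_1$, with Lie algebras $\mathfrak t_1,\mathfrak t_2$, and isogenies $\T_1\to\T_2$ and $\T_2\to\T_1$ with kernels $A$ and $A'$. After pullback to $\N_c$, the $H$-fixed points of $A$, $A'$, $\mathfrak t_1$, $\mathfrak t_2$ and $T_r$ are trivial.

\item If $\cS$ is connected and defined over $\Q$, then $f$ is a base change of a linearly reductive gerbe whose target is a gerbe over a number field.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\cS$ is connected.

\emph{Characteristic zero.} First let $G$ be linearly reductive over $\overline\Q$, and let $H_1,H_2\subseteq G_T$ be linearly reductive. The scheme of $g$ with $g^{-1}H_1g\subseteq H_2$ is an $H_2$-torsor over $(G_T/H_2)^{H_1}$, so it is smooth over $T$. Since sizes are locally constant, $H_1$ and $H_2$ are conjugate \'etale locally around any geometric point where they are conjugate.

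A subgroup defined over an algebraically closed extension of $\overline\Q$ spreads out over a variety. Comparison with a closed fiber shows that it is conjugate to a subgroup defined over $\overline\Q$. The functor of linearly reductive subgroups is therefore $\coprod_{(H)}G/N_G(H)$. The normalizers are reductive, so these schemes are affine. Their tangent spaces at $H$ have no $H$-invariants, because $\mathfrak g^H$ lies in the Lie algebra of $N_G(H)$.

Each $H$ is defined over a number field. This proves (1) for $\B\GL_n\to\spec\Q$, and shows that in this case each $\cW_c$ is a gerbe over a number field.

For general $f$, a quasi-affine map $\X\to\B\GL_n$ embeds $I_f$ in $\GL_n$. This exhibits $f$ as a base change of one of the gerbes $\gamma_c$ for $\GL_n$, which proves (3) and reduces us to that gerbe. Over $\overline\Q$ it is a finite union of maps $\B N\to\B(N/G)$, with $N=N_{\GL_n}(G)$. The group $N$ permutes the conjugacy classes of subgroups of $G$ through the finite group $\pi_0N$, and the Galois orbits are finite as well. This gives (1). In (2) take $q=\id$ and trivial tori.

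\emph{The remaining case.} By Lemma~\ref{lem:nice}, $I_f$ is an extension of a finite \'etale group $\Gamma$, of invertible order $n$, by a group $D$ of multiplicative type. Work locally, with $\Gamma$ constant and $D$ diagonalizable. For a linearly reductive subgroup $H$, the group $D_H=H\cap D$ is flat, hence of multiplicative type \cite[Corollary B.3.3]{Co}. The image $\Gamma_H$ of $H$ in $\Gamma$ is finite by (G4). Both are therefore locally constant.

Put $\overline D=D/D_H$. Given $D_H$ and $\Gamma_H$, the subgroups $H$ correspond to the splittings of an extension of $\Gamma_H$ by $\overline D$. For $i\geq1$, the groups $H^i(\Gamma_H,\overline D)$ are diagonalizable and killed by $n$, so they are finite \'etale. Hence splittings exist locally over an open and closed subscheme, and there their $D$-conjugacy classes form a torsor under $H^1(\Gamma_H,\overline D)$. Each class is a torsor under $D'=\overline D/\overline D{}^{\Gamma_H}$. The normalizer of $H$ is an extension of a finite \'etale subgroup of $\Gamma$ by $\ker(D\to D')$, so it is nice.

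Globally, $X(D)$ is generated by the finitely many weights of a faithful vector bundle, so it becomes constant on a finite \'etale cover. It follows that each component $\X_2$ of $\N/D$ is finite \'etale over $\X$. Its preimage $\N_c$ is a $D'$-torsor over $\X_2$. This proves (1).

Call a $\Gamma_H$-module \emph{moving} if it has no invariants after inverting $n$. This property passes to subquotients. It holds for $X(D')$, which is the product of $X(\overline D)$ with the augmentation ideal. Choose an integer $m$ prime to $n$ which kills the prime-to-$n$ torsion of $X(D')$. Put $A=D'[m]$ and $\X_1=\N_c/A$. Then $\X_1\to\X_2$ is a torsor under the group with characters $mX(D')$. The torsion of $mX(D')$ is killed by a power of $n$, so this group is smooth. Hence $r$ is smooth and $T_r$ has no invariants.

The group $X(A)$ is moving and has order prime to $n$, so it has no invariants. It is therefore a quotient of the moving lattice
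\[
\Lambda_1=\Z[X(A)]/\Z[X(A)]^{\Gamma_H}.
\]
Let $\Lambda_2$ be the kernel of $\Lambda_1\to X(A)$, and let $\T_i$ be the torus with characters $\Lambda_i$. The inclusions $m\Lambda_1\subseteq\Lambda_2\subseteq\Lambda_1$ give the two isogenies. Both quotients are moving and killed by $m$, which proves (2).
\end{proof}

\section{Fixed point functors}\label{sec:fp}

\subsection{Geometric fixed points}

Let $\gamma:\cG\to\M$ be a linearly reductive gerbe. The functor $Y\mapsto Y^\gamma$ on smooth stacks preserves products, Nisnevich squares and vector bundle torsors, and it sends $T^V$ to $T^{V^\gamma}$. It therefore extends to a symmetric monoidal left adjoint
\[
\Phi:\SH(\cG)\to\SH(\M).
\]
By construction $\Phi\gamma^*\simeq\id$, and $\Phi$ commutes with quasi-projective base change on $\M$. The next result extends \cite[\S4]{GH}; compare also \cite{Ha,AP}.

\begin{proposition}\label{prop:gfp}
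The ideal of objects killed by $\wP$ is generated by the spectra $S(V)_+$ with $V$ moving. The functors $\Phi$ and $\wP\otimes\gamma^*$ are inverse equivalences between $\wP\otimes\SH(\cG)$ and $\SH(\M)$. In particular, $\Phi\simeq\gamma_*(\wP\otimes-)$.
\end{proposition}

\begin{proof}
If $V$ is moving, then $S(V)$ has no fixed points. Conversely, let $p:Y\to\cG$ be smooth and affine without fixed points. The moving part of $p_*\cO$ generates the unit ideal. By the resolution property, $Y$ maps to $S(V)$ for some moving $V$. Thus $p_\#F$ is a retract of $S(V)_+\otimes p_\#F$. Together with (G2), this proves the first claim. It also shows that $\Phi$ kills the ideal.

Now let $Y$ be any smooth quasi-affine $\cG$-stack, and let $\nu$ be the normal bundle of its fixed locus. Neither the complement of the fixed locus nor $S(\nu)$ has fixed points. By purity, $\gamma^*Y^\gamma_+\to Y_+$ therefore becomes an equivalence after tensoring with $\wP$. This transformation is symmetric monoidal, so it extends to an equivalence $\wP\otimes\gamma^*\Phi\simeq\wP\otimes-$. The last claim follows by passing to right adjoints.
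\end{proof}

Let $a:Y\to\cG$ be affine, and let $i$ be the inclusion of its fixed locus. Suppose that $F\in\SH(Y)$ satisfies $a_*F\otimes\wP\simeq a_*(F\otimes a^*\wP)$. By Lemma~\ref{lem:E} and localization, $F\otimes a^*\wP\simeq i_*(i^*F\otimes\wP)$. Applying $\gamma_*a_*$ gives
\begin{equation}\label{eq:push}
\Phi(a_*F)\simeq a^\gamma_*\,\Phi(i^*F),
\end{equation}
compatibly with algebra and module structures.

For a linearly reductive gerbe $f:\X\to\cS$ and a component $c$, put
\[
\Phi^c=\Phi\, b_c^*:\SH(\X)\to\SH(\cW_c),\qquad \EE_c=\EE_{g_c}.
\]

\begin{proposition}\label{prop:cons}
The following hold.
\begin{enumerate}
\item If $|c|\ge s$, then $\Phi^c\EE_{<s}=0$. If $|c|<s$, then $\EE_c\otimes\Phi^c\wE_{<s}=0$.
\item The functors $\EE_c\otimes\Phi^c$ are jointly conservative.
\end{enumerate}
\end{proposition}

\begin{proof}
A stack of height $<s$ has no fixed points for a group of size $\ge s$. This gives the first half of (1). If $T\to\cW_c$ has trivial height over $\cS$, then $T\times_{\cW_c}\N_c$ has height $|c|$. The second half thus follows from Lemma~\ref{lem:E} and base change for $\Phi$.

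Suppose that $E$ is killed by all the functors in (2). We show by induction on height that $E$ vanishes on every quasi-projective $\X$-stack $\Y$. We may assume that $\Y$ is affine over $\X$. Apply Lemma~\ref{lem:max} to its good moduli space over $\cS$. This gives a gerbe $\cZ\to\M_0$ with $\M_0$ affine over $\cS$.

By induction, $E$ vanishes on $\Y\smallsetminus\cZ$ and on all $\cZ$-stacks without fixed points. It remains to show that $\Phi(E|_\cZ)=0$. On each connected component, the inertia of $\cZ$ defines an affine map $\M_0\to\cW_c$ for which $\cZ=\M_0\times_{\cW_c}\N_c$. By Lemma~\ref{lem:E}, $\EE_c$ pulls back to $\one$ on $\M_0$. So $\Phi(E|_\cZ)$ is the pullback of $\EE_c\otimes\Phi^cE=0$.
\end{proof}

\subsection{Changing the base}

\begin{lemma}[Contraction]\label{lem:contr}
Let $q:C\to\M$ be the spectrum of a finitely generated nonnegatively graded algebra with degree zero part $\cO_\M$. Let $k:C^\circ\to C$ be the complement of the vertex $e:\M\to C$. Suppose that the pullbacks of $F\in\SH(C^\circ)$ along the action and the projection $\Gm\times C^\circ\to C^\circ$ are equivalent. Then $(qk)_*F\simeq\Sigma(qk)_!F$.
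\end{lemma}

\begin{proof}
Let $\mu,\pr:\A^1\times C\to C$ be the action and the projection, and let $J$ be the inclusion of $\Gm\times C$.

Take $P=k_!F$. On $0\times C$ the map $\mu$ factors through $e$, so $\mu^*P\simeq J_!J^*\pr^*P$. Homotopy invariance and localization give $\pr_*\mu^*P=0$. Restriction to $1\times C$ shows that $q_*P$ is a retract of $q_*\mu_*\mu^*P=q_*\pr_*\mu^*P$. Hence $q_*k_!F=0$.

Dually, take $P=k_*F$. On $\Gm\times C$ both $\mu$ and $\pr$ are smooth with trivial tangent bundle, so $\mu^!P\simeq J_*J^*\pr^!P$. Hence $\pr_!\mu^!P=0$, and the retract $q_!k_*F$ of $q_!\pr_!\mu^!P$ vanishes.

Now apply $q_*$ and $q_!$ to the cofiber sequence $k_!F\to k_*F\to e_*e^*k_*F$. Both sides of the asserted equivalence are identified with $e^*k_*F$.
\end{proof}

\begin{theorem}[Proper base change]\label{thm:bc}
Let $\varphi:\Y\to\M$ be good and let $h:\M'\to\M$ be quasi-projective. Denote their base changes by $\varphi'$ and $h'$. The following canonical maps are equivalences:
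\begin{enumerate}
\item $h^*\varphi_*\to\varphi'_*h'^*$;
\item $\varphi_*E\otimes M\to\varphi_*(E\otimes\varphi^*M)$, for all $E$ and $M$;
\item $h_\#\varphi'_*\to\varphi_*h'_\#$, if $h$ is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
The main point is the following assertion.
\begin{quote}
$(*)$ If $Z\subseteq\M$ is closed and $E$ vanishes over $Z$, then $\varphi_*E$ vanishes on $Z$.
\end{quote}
It holds for finite morphisms, so we may assume that $\varphi_*\cO=\cO$. We argue by induction on the height $s$ of $\varphi$. Fix an object $E$ which vanishes over $Z$.

\emph{Step 1: $(*)$ holds for $K=S(V)_+\otimes E$ whenever $S(V)$ has height $<s$.}
Let $C$ be the good moduli space of $V\oplus V^\vee$ over $\M$. It is a cone as in Lemma~\ref{lem:contr}. Let $U\subseteq V\oplus V^\vee$ be the preimage of $C^\circ$, with projections $u:U\to\Y$ and $\psi:U\to C^\circ$. A linearly reductive group which fixes a nonzero covector also fixes a nonzero vector. Hence the good morphism $\psi$ has height $<s$.

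By induction, $F=\psi_*u^*K$ vanishes over $Z$. Since $u$ is invariant under scaling, smooth base change shows that $F$ satisfies the hypothesis of Lemma~\ref{lem:contr}. Therefore
\[
\varphi_*u_*u^*K\simeq(qk)_*F\simeq\Sigma(qk)_!F
\]
vanishes on $Z$.

Let $w:Q\to\Y$ be the quadric $\langle v,\xi\rangle=1$ in $V\oplus V^\vee$. The pairing is an invariant function of positive degree, so $Q\subseteq U$. Moreover $Q$ is a vector bundle torsor over $S(V)$. By \eqref{eq:dual}, $K$ is therefore in the image of $w_*w^*$. Hence the composite $K\to u_*u^*K\to w_*w^*K$ has a retraction, and Step 1 follows.

Let $i:\cZ\to\Y$ be as in Lemma~\ref{lem:max}, with gerbe $\gamma:\cZ\to\M_0$ and open complement $j$. By localization it suffices to treat $i_*i^*E$ and $j_\#j^*E$.

\emph{Step 2: $(*)$ holds for $i_*i^*E$.}
The object $\gamma_*(\wP\otimes i^*E)\simeq\Phi(i^*E)$ vanishes on $Z$, because $\Phi$ commutes with base change. By Proposition~\ref{prop:gfp}, the fiber of $i^*E\to\wP\otimes i^*E$ is built from objects $S(V)_+\otimes F\otimes i^*E$ with $V$ moving. Step 1, applied to $\gamma$, covers these.

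\emph{Step 3: $(*)$ holds for $j_\#j^*E$.}
We may pass to a vector bundle torsor or a Nisnevich cover of $\M$. So assume that $\M$ and $\Y$ are cohomologically affine, and work Nisnevich locally on $\spec R$, where $R=\Gamma(\Y,\cO)$. Away from the image of $\cZ$, the inductive hypothesis applies.

Choose a vector bundle $V$ with a section whose zero scheme is $\cZ$. Lift the projector onto the invariant part of $V|_\cZ$ to an endomorphism of $V$. Its characteristic polynomial has coefficients in $R$, and along $\cZ$ it is locally $t^a(t-1)^b$. By Hensel's lemma this factorization lifts to a Nisnevich neighborhood. There it gives a splitting $V=V'\oplus V''$, with $V'|_\cZ$ moving and $V''|_\cZ$ invariant.

The conormal sheaf of $\cZ$ is moving, so $V'^\vee$ already surjects onto it. Hence $V'^\vee$ generates the ideal of $\cZ$ near $\cZ$. By (G3) it does so everywhere after shrinking $\spec R$. Now $S(V')$ has height $<s$ and has a section over $\Y\smallsetminus\cZ$. So $j_\#j^*E$ is a retract of $S(V')_+\otimes j_\#j^*E$, and Step 1 applies. This proves $(*)$.

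\emph{Step 4: the three equivalences.}
By localization, $(*)$ gives (1) for closed immersions and (3) for open immersions. For smooth $h$, (1) follows by adjunction from (S2). Factoring $h$ proves (1) in general.

For (2) it suffices to treat $M=\bar p_*j_\#L$, with $\bar p$ projective, $j$ an open immersion and $L$ invertible. The cases already proved identify the map with $\bar p_*j_\#$ applied to the projection map for $L$. The latter is an equivalence because $L$ is dualizable.

By (1) and (2), the map in (3) is an equivalence on objects of the form $\varphi'^*M\otimes h'^*E$. For a general object $X$, write $h=\bar hj$ with $\bar h:\overline{\M}{}'\to\M$ projective and $j$ an open immersion. Let $\Gamma:\M'\to\overline{\M}{}'\times_\M\M'$ be the graph of $j$, and use the same letters for base changes along $\varphi$. Then $X\simeq\pr_{2*}\Gamma_*X$.

Exchange maps are compatible with pasting, and $h_\#\pr_{2*}\simeq\bar h_*\pr_{1\#}$ by (S2). So it suffices to treat the smooth map $\pr_1$ and the object $\Gamma_*X\simeq(j\times\id)_\#\Delta_*X$. The case of open immersions reduces this to $\pr_1:\M'\times_\M\M'\to\M'$ and the object $\Delta_*X\simeq\Delta_*\one\otimes\pr_1^*X$. This object has the special form above.
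\end{proof}

\subsection{Coinduction}

Let $f:\X\to\cS$ be a linearly reductive gerbe.

\begin{lemma}\label{lem:diag}
The diagonal of $f$ factors as $kd$, where $k$ is finite, $d$ is smooth and affine, and $d_\#\one$ is dualizable.
\end{lemma}

\begin{proof}
Assume that $\cS$ is connected. Let $\X\to\X'$ be the rigidification along $(I_f)^0_{\mathrm{sm}}$, and let $d$ be its diagonal. Then $k$ is a base change of the diagonal of $\X'\to\cS$, which is finite.

Suppose that $p:Y\to\Y$ is the complement of a relative normal crossings divisor in a smooth projective $\overline Y\to\Y$. We claim that $p_!T^V$ is dualizable for each vector bundle $V$ on $\overline Y$. The pushforward of $T^V$ from $\overline Y$ is dualizable by Atiyah duality. By localization it has a finite filtration whose layers are the $!$-pushforwards from the strata. Each boundary stratum is again the complement of such a divisor in a smooth projective $\Y$-stack mapping to $\overline Y$. The claim follows by induction on relative dimension. Taking $V=T_{\overline Y/\Y}$ shows that $p_\#\one$ is dualizable.

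It remains to compactify $d$ in this way. If $\cS$ is not defined over $\Q$, then $d$ is a torsor under a torus with finite monodromy. We use a smooth projective fan which is invariant under the monodromy \cite{CHS}. Over $\Q$, Proposition~\ref{prop:sub}(3) reduces us to the case where the target of $d$ has a smooth cover by the spectrum of a number field. We then apply functorial resolution of singularities \cite{Te} to a projective closure. Over such a target, regular stacks of finite type are smooth.
\end{proof}

\begin{proposition}\label{prop:coind}
Let $a:\Y\to\X$ be affine with $fa$ good, and let $h:\X'\to\X$ be quasi-projective. For $F\in\SH(\Y)$ and $X\in\SH(\X')$, the canonical map
\[
h^*a_*F\otimes X\to a'_*(h'^*F\otimes a'^*X)
\]
is an equivalence. If $a$ is smooth, then $a_\#\one$ is dualizable with dual $a_*\one$.
\end{proposition}

\begin{proof}
The graph $\Gamma:\Y\to\Y\times_\cS\X$ is a base change of the diagonal of $f$. By Lemma~\ref{lem:diag} and (S2), we have $\Gamma_*\Gamma^*\simeq\Gamma_*\one\otimes-$, and $\Gamma_*\one$ commutes with pullback. Since $F=\Gamma^*\pr_1^*F$, we obtain
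\[
a_*F\simeq\pr_{2*}(\Gamma_*\one\otimes\pr_1^*F),
\]
and similarly after base change. The morphism $\pr_2$ is good, so Theorem~\ref{thm:bc} gives the first claim. For smooth $a$, it follows that the internal hom $a_*a^*$ out of $a_\#\one$ is $a_*\one\otimes-$. This is the second claim.
\end{proof}

The proposition applies to the maps $b_c$ and $r$ of Proposition~\ref{prop:sub}. In particular, \eqref{eq:push} holds for their base changes, on objects pulled back from their sources.

\section{The motivic Adams isomorphism}\label{sec:adams}

Throughout this section $f:\X\to\cS$ is smooth and good.

\subsection{Quotient spectra}

By (G2), free objects are generated by the $u_\#F$, where $u:T\to\X$ is smooth, affine and of trivial height. By (G3) and (G5), the composite $w=fu$ is then smooth and affine. We call such a $u$ a \emph{free chart}.

Since $\map(u_\#F,f^*M)\simeq\map(w_\#F,M)$, the functor $f^*$ has a partial left adjoint $f_\#$, defined on free objects. It preserves colimits and is $\SH(\cS)$-linear. The \emph{motivic homotopy orbits} of $E$ are
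\[
E_{\hh f}=f_\#(\EE_f\otimes E).
\]
For $f:\B W\to B$ we write $E_{\hh W}$. For finite constant groups this is the functor of \cite{GH}.

\subsection{The Adams transformation}

Let $\Delta:\X\to\X\times_\cS\X$ be the diagonal. The \emph{dualizing spectrum} of $f$ is
\[
\D_f=\pr_{1*}\Delta_!\Delta^!\one .
\]
For $f:\B W\to B$ we write $\D_W$. The counit $\Delta_!\Delta^!\one\to\one$ gives a map
\[
\Delta_!\Delta^!\one\otimes\pr_1^*E\simeq\Delta_!\Delta^!\one\otimes\pr_2^*E\to\pr_2^*E.
\]
Applying $\pr_{1*}$ and the projection formula, we obtain
\[
\D_f\otimes E\to\pr_{1*}\pr_2^*E\leftarrow f^*f_*E .
\]
By smooth base change, the right-hand arrow is an equivalence on each free chart. If $E$ is free, the left-hand arrow therefore lifts uniquely to $f^*f_*E$. The adjoint of this lift is the \emph{Adams transformation}
\[
\tau:f_\#(\D_f\otimes E)\to f_*E.
\]

\begin{theorem}[Adams isomorphism]\label{thm:adams}
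The map $\tau$ is an equivalence for every free $E$.
\end{theorem}

\begin{proof}
We may assume that $E=u_\#F$ for a free chart $u$. Write $\pi:\X_T\to T$ and $p:\X_T\to\X$ for the projections of $\X_T=T\times_\cS\X$. Put $v=u\times\id:\X_T\to\X\times_\cS\X$. The graph $\Gamma:T\to\X_T$ of $u$ is the base change of $\Delta$ along $v$. Hence
\[
\Delta_!\Delta^!\one\otimes\pr_1^*E\simeq v_\#X,\qquad\text{where } X=\Gamma_!(\Gamma^!\one\otimes F).
\]
The map $v_\#X\to\pr_2^*E$ corresponds to a map $X\to p^*E$, and hence to a map $\alpha:p_\#X\to E$.

Both $p$ and $u=p\Gamma$ are smooth and affine. By purity, $\Gamma^!\one$ is invertible, and $\Gamma^!\one\otimes u^*E'\to\Gamma^!p^*E'$ is an equivalence for all $E'$. Precomposition with $\alpha$ is the composite
\[
\map(F,u^*E')\simeq\map(\Gamma^!\one\otimes F,\Gamma^!\one\otimes u^*E')\simeq\map(\Gamma^!\one\otimes F,\Gamma^!p^*E').
\]
So $\alpha$ is an equivalence.

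Theorem~\ref{thm:bc}(3) for $\pr_1$ gives $\D_f\otimes E\simeq\pr_{1*}v_\#X\simeq u_\#\pi_*X$. Under this equivalence, $\tau$ is adjoint to the map $\pi_*X\to\pi_*p^*E\simeq w^*f_*E$. That is, $\tau$ is the composite
\[
w_\#\pi_*X\to f_*p_\#X\xrightarrow{f_*\alpha}f_*E .
\]
The first map is an equivalence by Theorem~\ref{thm:bc}(3) for $f$.
\end{proof}

\begin{remark}
A proper \'etale morphism of stacks is smooth and good, because its relative stabilizers are tame. Its diagonal is finite \'etale, so $\D_f\simeq\one$. In this case $\tau$ is the norm map in the sense of \cite{HL}, induced by $\pr_1^*E\to\Delta_*E\simeq\Delta_\#E\to\pr_2^*E$. Thus Theorem~\ref{thm:adams} answers the first question of \cite[\S1.4]{Ba} for the stacks considered here.
\end{remark}

\subsection{The dualizing spectrum}

\begin{proposition}\label{prop:inv}
Suppose that $f$ is a linearly reductive gerbe followed by a finite \'etale map. Then $u^*\D_f$ is invertible for every free chart $u$.
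\end{proposition}

\begin{proof}
The finite \'etale factor does not affect $\D_f$, and $\D_f$ commutes with smooth base change on $\cS$. So we may assume that $f$ is a gerbe with a section $a$, and must show that $a^*\D_f$ is invertible.

By Proposition~\ref{prop:coind} and Lemma~\ref{lem:E}, the object $a_*\one$ is free. Proposition~\ref{prop:coind} also gives $\D_f\otimes a_*\one\simeq a_*a^*\D_f\simeq a_*\one\otimes f^*a^*\D_f$. Hence
\[
\one\simeq f_*a_*\one\simeq f_\#(\D_f\otimes a_*\one)\simeq f_\#a_*\one\otimes a^*\D_f .\qedhere
\]
\end{proof}

\begin{example}\label{ex:D}
Let $a:B\to\B W$ be the atlas. If $t$ is a torsor under $\Gm^r$, then \eqref{eq:dual} gives $t_\#t^*\simeq\Sigma^{r,r}t_*t^*$.
\begin{enumerate}
\item Let $W$ be diagonalizable of dimension $r$. Then $\EE_f\otimes\D_W\simeq\Sigma^{r,r}\EE_f$.

Indeed, a shear of $\B W\times\B W$ carries $\Delta$ to $\id\times a$. This yields a map $f^*f_*a_!a^!\one\to\D_W$, which is an equivalence on free charts by smooth base change. If $W$ is finite, then $a$ is finite and $a^!\one\simeq\one$. To see the latter, embed $W$ in a split torus $\T$. Then $a$ is the unit section of $\T/W$ followed by the $\T$-torsor $\T/W\to\B W$. In general $W$ is the product of a finite group and $\Gm^r$, so $a_!a^!\one\simeq\Sigma^{r,r}a_*\one$.

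\item Let $W$ be split reductive in characteristic zero, of rank $r$ and with $N$ positive roots. Then $a^*\D_W\simeq f_*a_\#\one\simeq S^{2N+r,N+r}$.

Indeed, $a$ is a composite of vector bundle torsors, a $\Gm^r$-torsor, and the flag bundle. The tangent bundle of the flag bundle becomes trivial on $B$. Hence $a_\#\one\simeq\Sigma^{2N,N}\Sigma^{r,r}a_*\one$.
\end{enumerate}
\end{example}

\section{Splitting motivic spectra over a gerbe}\label{sec:split}

Throughout this section $f:\X\to\cS$ is a linearly reductive gerbe.

\subsection{The transfer}

Fix a component $c$, with $b=rq$ as in Proposition~\ref{prop:sub}. For $a:\Y\to\X$ equal to $b$ or $r$, and for any component $c'$, let $\Y^{c'}\to\cW_{c'}$ be the fixed locus of $\Y\times_\X\N_{c'}$. Formula \eqref{eq:push} computes $\Phi^{c'}a_*F$ as a pushforward from $\Y^{c'}$.

The map $q$ defines a section of $\X_1^c\to\cW_c$. This section is open and closed, since $r$ is smooth and $q^*T_r$ has no invariants. Its preimage in $\N_c^c$ is the diagonal section, since $A$ has trivial fixed points. These sections define natural direct summands
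\[
\Phi(q^*F)\subseteq\Phi^c(r_*F)\qquad\text{and}\qquad\Phi(F)\subseteq\Phi^c(b_*F),
\]
which we call \emph{principal}. They are cut out by idempotents in the algebras $\Phi^c(r_*\one)$ and $\Phi^c(b_*\one)$, and they correspond to each other under $b_*=r_*q_*$.

\begin{proposition}\label{prop:tr}
There is a map $\tr:b_*\one\to\one$ such that $\Phi^c(\tr)$ restricts to an equivalence on the principal summand.
\end{proposition}

\begin{proof}
The commutative algebra $r_*\one$ is dualizable by Proposition~\ref{prop:coind}, so it has a trace $\tr_r:r_*\one\to\one$. The symmetric monoidal functor $\Phi^c$ carries $\tr_r$ to the trace of a product algebra $\one\times R'$. That trace is the identity on the principal factor. It therefore suffices to construct $\tr_q:q_*\one\to\one$ with $\Phi q^*(\tr_q)$ an equivalence, and to put $\tr=\tr_r\circ r_*(\tr_q)$.

Write $P=\N_c$ for the $A$-torsor over $\X_1$, and let $P_1$ be the induced $\T_1$-torsor. There is a map $P_1\to\T_2$ whose fiber over the unit section is $P$. The tangent bundle of $P_1$ is pulled back from $\mathfrak t_1$, and $q$ is finite. So localization and (S2) give a map
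\[
\kappa:\Sigma^{\mathfrak t_1}q_*\one\simeq P_1/(P_1\smallsetminus P)\longrightarrow\T_2/(\T_2\smallsetminus1)\simeq T^{\mathfrak t_2}.
\]
After pullback to $\N_c$, the fixed loci of $P_1$ and $\T_2$ are \'etale over $\cW_c$, and the fixed locus of $P$ is $\cW_c$ itself. So $\Phi q^*(\kappa)$ is the identity of $S^0$.

Apply the same construction to the isogeny $\T_2\to\T_1$ and the trivial $A'$-torsor $q'$. Precomposing with the unit $\one\to q'_*\one$ gives
\[
\kappa':T^{\mathfrak t_2}\to\Sigma^{\mathfrak t_2}q'_*\one\to T^{\mathfrak t_1}.
\]
The functor $\Phi q^*$ inverts the second arrow, as before. It inverts the first by \eqref{eq:push}, since $A'$ has trivial fixed points. Put $\tr_q=\Sigma^{-\mathfrak t_1}(\kappa'\kappa)$.
\end{proof}

\subsection{The splitting}

\begin{definition}
A \emph{splitting} of $E\in\SH(\X)$ is a family of maps $\sigma_c:\gamma_c^*\Phi^cE\to b_c^*E$ such that each $\Phi(\sigma_c)$ is the identity.
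\end{definition}

Equivalently, a splitting is a section of each map $\gamma_{c*}b_c^*E\to\Phi^cE$, which is the notion used in \cite{GH}. Suspension spectra are naturally split by the inclusions of fixed loci.

Let $E$ be split. Put $M_c=\EE_c\otimes\Phi^cE$ and $F_c=\gamma_c^*M_c$, and define
\[
\theta_c:b_{c*}F_c\to b_{c*}b_c^*E\simeq b_{c*}\one\otimes E\xrightarrow{\tr}E .
\]
Here the first map is induced by $\sigma_c$, and the equivalence is Proposition~\ref{prop:coind}. Let $\Theta_c$ be the composite
\[
(\D_{g_c}\otimes\Phi^cE)_{\hh g_c}\xrightarrow[\sim]{\ \tau\ }g_{c*}M_c\to g_{c*}\gamma_{c*}F_c=f_*b_{c*}F_c\xrightarrow{f_*\theta_c}f_*E .
\]

\begin{theorem}[Motivic tom Dieck splitting]\label{thm:main}
Let $f:\X\to\cS$ be a linearly reductive gerbe and let $E\in\SH(\X)$ be split. Then
\[
\Theta=(\Theta_c):\bigoplus_c(\D_{g_c}\otimes\Phi^cE)_{\hh g_c}\longrightarrow f_*E
\]
is an equivalence.
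\end{theorem}

\begin{proof}
We make three claims about a size $s$.

\emph{(a) If $|c|=s$, then $b_*F_c$ lies in the ideal of $\EE_{\le s}$, and the map $g_*M_c\to f_*(\wE_{<s}\otimes b_*F_c)$ is an equivalence.}

The object $F_c$ is built from $\#$-pushforwards from the gerbes $\cG_T=T\times_{\cW_c}\N_c$, where $T$ is a free chart of $g_c$. These gerbes have height $s$ over $\cS$. By Lemma~\ref{lem:E}, $\wE_{\le s}$ vanishes on them. So Proposition~\ref{prop:coind} gives
\[
\wE_{\le s}\otimes b_*F_c\simeq b_*(b^*\wE_{\le s}\otimes F_c)=0 .
\]
Next consider the maps $b^*\wE_{<s}\to b^*\wE_{<s}\otimes\wP\leftarrow\wP$. By Lemma~\ref{lem:E} both are equivalences on each $\cG_T$, and hence after tensoring with $F_c$. Therefore
\[
f_*(\wE_{<s}\otimes b_*F_c)\simeq g_*\gamma_*(\wP\otimes\gamma^*M_c).
\]
The unit map identifies this with $g_*M_c$, by Proposition~\ref{prop:gfp}.

\emph{(b) If $|c|=|c'|=s$, then $\Phi^{c'}b_{c*}F_c$ vanishes for $c'\neq c$, and it equals its principal summand $M_c$ for $c'=c$.}

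A geometric point of the fixed locus $\N_c^{c'}$ is a pair of subgroups $H,H'$, of types $c$ and $c'$, such that $H'$ normalizes $H$. The two groups have the same size. So away from the diagonal section, $H'$ is not contained in $H$, and it has nontrivial image in the Weyl group of $H$. It then has no fixed points on a free chart of $g_c$. Thus the geometric $H'$-fixed points of $F_c$ vanish there. Now apply \eqref{eq:push}.

\emph{(c) The maps $\theta_c$ induce an equivalence}
\[
\bigoplus_{|c|=s}\wE_{<s}\otimes b_{c*}F_c\longrightarrow\wE_{<s}\otimes\EE_{\le s}\otimes E .
\]

The map exists by (a). By Proposition~\ref{prop:cons}, it suffices to apply each functor $\EE_{c'}\otimes\Phi^{c'}$. If $|c'|\ne s$, both sides vanish, by (a) and Proposition~\ref{prop:cons}(1). If $|c'|=s$, the target becomes $M_{c'}$, and by (b) so does the source.

In this last case, the first map in $\theta_{c'}$ sends $M_{c'}$ to the principal summand $\Phi^{c'}E$ by the canonical map, because $\Phi(\sigma_{c'})=\id$. By Proposition~\ref{prop:tr}, the transfer acts on that summand by an automorphism. This proves (c).

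By (a), the maps $\Theta_c$ with $|c|<s$ lift canonically to a map
\[
\Theta_{<s}:\bigoplus_{|c|<s}g_{c*}M_c\to f_*(\EE_{<s}\otimes E).
\]
We show by transfinite induction that $\Theta_{<s}$ is an equivalence, allowing $s=\infty$. For the least size, both sides vanish. In passing from $s$ to its successor, the induced map on cofibers is an equivalence by (a) and (c). At a limit stage we have $\EE_{<s}\simeq\colim_{t<s}\EE_{<t}$, because each generator has a height, and $f_*$ preserves colimits. Finally $\EE_{<\infty}=\one$, so $\Theta_{<\infty}=\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $f:\B G\to B$ and $E=\Sigma^\infty X$. By Proposition~\ref{prop:sub}, each $\N_c$ is a gerbe over a connected finite \'etale $B$-scheme. The supposition on representatives gives this scheme a section, so it is $B$. Thus $\N_c=\B N_G(H)$ and $\cW_c=\B\W H$, and $\Phi^cE=\Sigma^\infty X^H$.
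\end{proof}

If $N\trianglelefteq G$ acts trivially on $S$, Theorem~\ref{thm:main} applied to $[S/G]\to[S/(G/N)]$ splits $E^N$ as a $G/N$-spectrum. For finite constant $G$, the components $c$ are given by the $G$-conjugacy classes of subgroups of $N$, and we obtain the relative splitting of \cite[\S7]{GH}.

\subsection{Applications}

\begin{corollary}
Let $\T$ be a split torus over a perfect field $k$. For a closed subgroup scheme $H$, put $r_H=\dim\T/H$. Then
\[
\one^\T\simeq\bigoplus_{H\subseteq\T}\Sigma^{r_H,r_H}\Sigma^\infty(\mathbb P^\infty)^{r_H}_+
\qquad\text{and}\qquad
[\one,\one]^\T\cong\bigoplus_{H\subseteq\T}K^{\mathrm{MW}}_{r_H}(k).
\]
\end{corollary}

\begin{proof}
Each Weyl group is isomorphic to $\Gm^r$, with $r=r_H$. The spectrum $\colim_n(\A^n\smallsetminus0)^r_+$ is free. Its map to $\one$ is an equivalence on free charts, because line bundles on affine schemes are globally generated. So it is the universal free spectrum, and its quotient is $\Sigma^\infty(\mathbb P^\infty)^r_+$. The first formula follows from Example~\ref{ex:D}.

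The reduced suspension spectrum of $(\mathbb P^\infty)^r$ is $1$-connective in the homotopy $t$-structure. The second formula therefore follows from Morel's isomorphism $[\one,\Gm^{\wedge r}]\cong K_r^{\mathrm{MW}}(k)$ \cite{Mo}.
\end{proof}

In the same way, $\one^{\mu_p}\simeq\one\oplus\one_{\hh\mu_p}$ over any connected noetherian affine base, whether or not $p$ is invertible.

\begin{remark}\label{rem:wild}
The definition of $\SH(\B G)$ makes sense for $G=\Z/p$ over a field $k$ of characteristic $p$, but the splitting fails. The translation action on $\A^1$ gives a vector bundle torsor $u:[\A^1/G]\to\B G$, so $u^*$ is fully faithful. Since $[\A^1/G]\cong\A^1$, we get $\one^G\simeq\one$. This spectrum is indecomposable, because $\mathrm{GW}(k)$ has no nontrivial idempotents. The tom Dieck formula would make it the sum of the two nonzero spectra $\one$ and $\Sigma^\infty\B_{\text{\'et}}G_+$.
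\end{remark}

\end{document}
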